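# A presentation of the geometric monodromy group of plane curve singularities

Claude

*Autonomous unpublished manuscript*

## §1. Introduction

Let $f:(\mathbb C^2,0)\to(\mathbb C,0)$ be an isolated singularity with Milnor number $\mu$ and Milnor fiber $F$. Let $\pi_f$ be the fundamental group of the complement of the discriminant in a versal unfolding. It acts on $F$ by mapping classes that fix the boundary, and its image $\Gamma_f$ is *the geometric monodromy group*. A divide for $f$ provides $\mu$ vanishing cycles whose Dehn twists generate $\Gamma_f$ [AC1, G-Z].

Our surfaces are compact, connected and oriented, with nonempty boundary. For a surface $S$ with a framing of its tangent bundle, the *framed mapping class group* $G(S)$ is the stabilizer of the framing up to homotopy relative to $\partial S$. A simple closed curve $c$ is *admissible* if its winding number is zero. The right Dehn twist $T_c$ then lies in $G(S)$.

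In a group we put $g*h=ghg^{-1}$ and $[g,h]=ghg^{-1}h^{-1}$, and we say that $g$ and $h$ *braid* if $ghg=hgh$. The *Artin group* $A(Y)$ of a graph $Y$ is generated by the vertices. Adjacent vertices braid, and the other pairs commute.

A'Campo ends [AC2] by asking for generators and relations for $\Gamma_f$, if possible in terms of a divide, and he singles out the singularities $y^p-x^q$. For the types $A$ and $D$ the group $\Gamma_f$ is the Artin group [P-V]. Labruère [La] and Wajnryb [W] showed that other trees of curves satisfy further relations. Lönne presented $\pi_f$ for $y^p-x^q$ [Lö]. Portilla Cuadrado and Salter identified $\Gamma_f$ with $G(F)$ [PC-S], using the generating sets of Calderon and Salter [C-S]. These works leave open the defining relations of $\Gamma_f$.

We solve A'Campo's problem for all but finitely many topological types. It is proved in Section 6 that, for $\mu\ge50$ and $f$ not of type $A$ or $D$, *the group $\Gamma_f$ is defined by the Artin and triangle relations of a divide together with two further relations*. These two relations are the same words for every singularity. The first says that two curves in a configuration $\tilde D_4$ are disjoint. The second says that a configuration $E_8$ and a configuration $A_8$ have the same boundary. They can be merged into a single relation.

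For $y^p-x^q$ with $q\ge16$ we write the presentation in closed form, and we find that the kernel of $\pi_f\to\Gamma_f$ is the normal closure of one element. For an irreducible singularity with $\mu\ge20$, not of type $A$, the group $\Gamma_f$ is the Artin group of a tree modulo one relation. This is an analogue of Matsumoto's presentation of the full mapping class group [Ma].

The method is to remove vanishing cycles one at a time. A simply connected complex of arcs shows that all missing relations come from one tree with sixteen vertices. There the first relation makes all the others central, by an argument modeled on Steinberg's proof that $K_2$ is central [Mi, §5]. The central kernel is then computed from homology.

We use the following results.

**(A)** [PC-S, Theorems A, B] Let $F$ have genus at least 5, and let $f$ not be of type $A$ or $D$. Then $\Gamma_f=G(F)$ for the Hamiltonian framing, and every nonseparating admissible curve is a vanishing cycle.

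**(B)** [C-S, Theorem B] Let $S$ have genus at least 5 and be a regular neighborhood of admissible curves that intersect in the pattern of a tree containing $E_6$. Then the twists about these curves generate $G(S)$.

**(C)** [RW, Theorem 2.9 and §1.1] In genus at least 2, the framings that agree on $\partial S$ with a given one form two orbits under the mapping class group, distinguished by an Arf invariant. In genus at least 10, the group $G(S)$ has the homology of a component of $\Omega^2QS^0$ in degrees at most 2. This component has $\pi_1=\mathbb Z/24$ and $\pi_2=0$, so
$$H_1(G(S))=\mathbb Z/24,\qquad H_2(G(S))=0.$$

**(D)** [P-V] An Artin group of type $A$ or $D$ acts faithfully on a regular neighborhood of the corresponding configuration of curves.

The theorems of [H-V-W] and [Lö] are stated where they are needed.

## §2. Braid words, chords and divides

A *word* is a positive word $w$ in the braid generators $\sigma_1,\dots,\sigma_{m-1}$ that contains each of them. We place its letters on a circle and give the letters $\sigma_i$ the *color* $i$. A *chord* $x_{st}=x_{ts}$ joins two distinct letters $s,t$ of one color. It is a *brick* if these letters are consecutive in their color.

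Let $S(w)$ be the Seifert surface of the closed braid, made of $m$ discs and one band for each letter. The chord $x_{st}$ determines a curve through the bands $s$ and $t$. We read words in the direction for which $T_{x_{rs}}(x_{st})=x_{rt}$ when $r,s,t$ are in cyclic order. Let $B(w)$ be generated by the chords, with the following relations.

1. Within one color, $x_{rs}*x_{st}=x_{rt}$ for $r,s,t$ in cyclic order, and disjoint chords commute.
2. Chords of adjacent colors braid if they cross, and commute otherwise.
3. Chords whose colors differ by at least two commute.

The relations (1) define the braid group on the letters of one color [B-K-L]. Any path of chords through all these letters, without self-crossing, is a system of Artin generators for it. The group $B(w)$ is a cyclic form of the secondary braid group of Baader and Lönne [B-L].

Omitting one brick in each color with at least three letters, we get a basis of $H_1(S(w))$. We frame $S(w)$ so that these bricks are admissible. Then all chords are admissible, and Dehn twists define
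$$\rho_w:B(w)\to G(w):=G(S(w)).$$
The *degree* $B(w)\to\mathbb Z$ sends each chord to 1. A *subword* $w_0$ is obtained by deleting letters. It gives a subsurface $S(w_0)\subset S(w)$ and a homomorphism $B(w_0)\to B(w)$.

Words are *equivalent*, written $\sim$, if they are related by rotations, braid relations, and removal of the last color when it occurs only once. The next lemma is essentially in [B-L]. We prove it because we need the substitutions.

**Lemma 1.** *An equivalence induces an isomorphism of the groups $B(w)$ and a diffeomorphism of the framed surfaces, compatible with $\rho_w$. Chords go to conjugates of chords. The isomorphism commutes with the insertion of a letter that takes no part in the moves.*

**Proof.** Only the passage from $w=u\sigma_i\sigma_{i+1}\sigma_i$ to $w^*=u\sigma_{i+1}\sigma_i\sigma_{i+1}$ changes anything. Both words contain $w_0=u\sigma_i\sigma_{i+1}$, whose last two letters we call $r,t$. The word $w$ has a new letter $r'$, and $w^*$ has a new letter $t'$. Put $z=x_{rr'}$ in $B(w)$ and $z=x_{t't}$ in $B(w^*)$. The other new chords are
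$$x_{sr'}=z^{-1}*x_{sr}\ \text{ in }B(w),\qquad x_{vt'}=z*x_{vt}\ \text{ in }B(w^*).$$

Both groups are thus generated by $B(w_0)$ and $z$. In both, $z$ commutes with the chords of $u$ and braids with all $x_{sr}$ and $x_{vt}$. The remaining relations of $B(w)$ say that $z^{-1}*x_{sr}$ and $x_{vt}$ commute if $x_{sr}$ crosses $x_{vt}$, and braid otherwise. The remaining relations of $B(w^*)$ are their conjugates by $z$.

Slide one foot of $r'$ over the band $r$, and one foot of $t'$ over the band $t$. Both surfaces become $S(w_0)$ with an annulus of core $z$ plumbed on. In both cases it is plumbed along the arc that cuts off the feet of $r$ and $t$ in their common disc. ∎

**Lemma 2** (compare [F]). *If $f$ satisfies the hypotheses of (A) and its link is the closure of $w$, then $\Gamma_f=G(w)$ and all chords are vanishing cycles.*

**Proof.** The surface $S(w)$ is a fiber surface, and its monodromy $h$ is a product of twists about bricks [St]. So we may identify it with $F$, and $h$ preserves both framings. Their difference in $H^1(F)$ therefore vanishes on $h(\alpha)-\alpha$ for every arc $\alpha$. These classes generate $H_1(F)$, because the variation is an isomorphism. Hence the framings are freely homotopic and have the same stabilizer. Now apply (A). ∎

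We use the divides that Gusein-Zade built from Chebyshev polynomials [G-Z], in the following form (see also [C-P, PC]). Each topological type has an equation whose branches are $x=t^n$, $y=\sum_{k\ge n}c_kt^k$, with finitely many real coefficients. Let $m$ be the multiplicity. For small $\varepsilon$, project $\{f=0,\ |x|=\varepsilon\}$ by $(x,y)\mapsto(\operatorname{Re}x,\operatorname{Re}y)$. This replaces the powers of $t$ by rescaled Chebyshev polynomials. After a small generic perturbation of $y$, and with its ends slightly prolonged, the image is a divide $P$. We call it a *Chebyshev divide* of $f$.

Over $[-\varepsilon,\varepsilon]$ the divide consists of $m$ graphs, numbered from the bottom. *Row $i$* lies between the graphs $i$ and $i+1$. Its *events* are the points where these graphs meet. They are double points, or vertical tangents over $\pm\varepsilon$.

Consider the braid of the roots $y$ over the circle $|x|=\varepsilon$. A double point gives two crossings, $s$ on the upper half circle and $\bar s$ on the lower. A vertical tangent gives one crossing $s=\bar s$. The differences of the roots have positive order in $x$, so all crossings are positive. Thus the link of $f$ is the closure of a word $w_P$ [C-P].

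Let $\Delta_m$ be the half twist, and put
$$\Omega=\Delta_m^2\ \text{ for }m\ge4,\qquad \Omega=\Delta_3^4\ \text{ for }m=3.$$
The differences of the roots have order at least 1. If $m=3$ and $f$ is not simple, they have order at least 2. Dividing the roots by $x$, respectively $x^2$, therefore leaves a positive braid. So *if $f$ is not simple, the braid of $w_P$ is $\Omega u$ with $u$ positive*.

The *diagram* of $P$ has the double points and the bounded regions as vertices. A region is joined to the double points on its boundary and to the regions with which it shares a side. A triangle consists of a double point $d$, a region $r_+$ in an even row and a region $r_-$ in an odd row. Let $B(P)$ be the Artin group of the diagram modulo the *triangle relations*
$$[\,r_-,\ d*r_+\,]=1.$$
An equivalent form is $[r_+,r_-*d]=1$.

**Lemma 3.** *The group $B(P)$ is isomorphic to $B(w_P)$, with vertices going to chords.*

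**Proof.** We read the upper half circle from left to right. Send a double point $s$ to $x_{s\bar s}$. Send the region between consecutive events $s<t$ to $x_{s\bar t}$ in an even row, and to $x_{\bar st}$ in an odd row. In each color these *path chords* form a zigzag through all letters. They meet exactly as the diagram prescribes.

Two consecutive path chords span a triangle whose third side is a brick, equal to $d*r_+$ or $r_-*d$. So the triangle relations hold in $B(w_P)$. Conversely, we must derive the relations (2) in $B(P)$.

Let $x$ be a path chord. The path chords of an adjacent color that cross $x$ are consecutive. By the triangle relations, $x$ commutes with the third side of each consecutive pair of them. It also commutes with the path chords of that color that it does not cross. On each side of $x$, these commuting chords form a path without self-crossing through all letters of that color. Hence a path chord commutes with every chord of adjacent color that it does not cross.

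Next let $x$ and $y$ be noncrossing bricks of adjacent colors, neither a path chord. Say $x$ is even and lies over the interval $(s,t)$, while $y$ lies over $(u,v)$. Each is the third side of a triangle as above. By the previous step they commute, unless each separates the other from the apex of its triangle. This cannot happen:

- If they lie on the same half circle, each would be nested in the other.
- If $x$ is upper and $y$ is lower, the apices are $\bar t$ and $v$. We would have $u<t<v$ and $s<v<t$.
- If $x$ is lower and $y$ is upper, the apices are $s$ and $\bar u$. We would have $u<s<v$ and $s<u<t$.

Any two noncrossing chords of adjacent colors are separated by a line, and each is a word in the bricks on its side. So they commute.

Finally let $x$ and $y$ cross. Conjugation by chords that commute with $y$ moves each end of $x$ freely on its side of $y$. We may thus replace $x$, and then $y$, by a path chord. So $x$ and $y$ braid. ∎

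## §3. Arcs with prescribed winding number

**Lemma 4.** *Let $X\subset S$ be a union of curves and arcs whose complement is connected and has genus at least 2. Suppose that a mapping class $g$ preserves the framing along $X\cup\partial S$, up to homotopy relative to $\partial S$. Then some element of $G(S)$ agrees with $g$ on $X$.*

**Proof.** We may assume that the framing and its pullback by $g$ agree near $X$. By (C), the framings that agree with them near $X\cup\partial S$ form two orbits under the mapping class group of the complement. These orbits map onto the two orbits on $S$, because a change inside a one-holed torus can change the Arf invariant. So they map bijectively. Hence $g$ can be corrected by a class supported in the complement. ∎

Let $S$ have genus $g$. Choose distinct points $p,q\in\partial S$, lying on $\nu\in\{1,2\}$ boundary components, and put $n(S)=2g+\nu$. A simplex of the *disordered arc complex* $\mathcal D(S)$ is a system of arcs from $p$ to $q$ with disjoint interiors and connected complement, whose anticlockwise orders at $p$ and $q$ agree.

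Harr, Vistrup and Wahl proved that $\mathcal D(S)$ is $\frac{n(S)-5}{3}$-connected [H-V-W, Theorem C]. So it is nonempty for $n\ge2$, connected for $n\ge5$ and simply connected for $n\ge8$. The mapping class group is transitive on the simplices of each dimension.

For a simplex $\sigma$ with $|\sigma|$ arcs, let $S_\sigma$ be the cut surface, with $p$ and $q$ placed in the last corners. Then $n(S_\sigma)=n(S)-|\sigma|$, and the simplices that can follow $\sigma$ form $\mathcal D(S_\sigma)$. The simplices that can precede $\sigma$ have the same description, with the first corners.

We fix the tangent directions of the arcs at $p$ and $q$. Their winding numbers then lie in one coset of $\mathbb Z$. Fix $\omega$ in this coset, and let $W(S)\subset\mathcal D(S)$ be spanned by the arcs of winding number $\omega$. The connectedness of a related graph is proved in [C-S].

**Lemma 5.** *The complex $W(S)$ is nonempty for $n\ge4$, connected for $n\ge9$ and simply connected for $n\ge14$.*

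**Proof.** *Nonempty.* After cutting along arcs, we may assume that $S$ is a torus with two boundary components $\partial_p,\partial_q$. All arcs from $p$ to $q$ are then nonseparating. A twist about a curve that meets an arc once changes the winding number of the arc by that of the curve, up to sign.

The winding numbers of $\partial_p$ and $\partial_q$ have sum $\pm2$. If they are odd, they are coprime, and boundary twists reach $\omega$. If they are even, take two disjoint nonseparating curves that bound a pair of pants with $\partial_p$. One of them has odd winding number. Start from an arc crossing that curve once, and twist about the curve and the boundary components.

*Cone points.* Let $|\sigma|=4$. A neighborhood of $\sigma$ is a two-holed torus as above, so it contains an arc $\beta$ of winding number $\omega$. Let $\tau$ be a simplex of $W(S_\sigma)$. Then $\beta$ precedes $\tau$ at both ends. The arcs of $\sigma\cup\tau$ are independent in $H_1(S,\partial S)$, and $\beta$ is a nonzero combination of the arcs of $\sigma$. So $\beta\cup\tau$ does not separate. Thus $W(S_\sigma)$ lies in the star of $\beta$.

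*Connected.* We claim that for $n\ge6$, a function on the vertices of $W(S)$ is constant if it is constant on $W(S_\alpha)$ for every vertex $\alpha$ of $\mathcal D(S)$. For an edge $\alpha\alpha'$, the nonempty complex $W(S_{\alpha\alpha'})$ lies in both $W(S_\alpha)$ and $W(S_{\alpha'})$. Moreover $\mathcal D(S)$ is connected, and every vertex of $W(S)$ is preceded by some $\alpha$. This proves the claim.

Now let $n\ge9$. A locally constant function is constant on each $W(S_\sigma)$ with $|\sigma|=4$. By the claim, the same follows for $|\sigma|=3,2,1,0$ in turn.

*Simply connected.* We claim that for $n\ge11$, a covering of $W(S)$ is trivial if it is trivial over every $W(S_\alpha)$. The complex $W(S_\sigma)$ is connected for $|\sigma|\le2$ and nonempty for $|\sigma|=3$. So the sets of sections over the $W(S_\alpha)$ form a local system on $\mathcal D(S)$. Since $\mathcal D(S)$ is simply connected, each such section belongs to a compatible family $(s_\alpha)$.

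For a vertex $\beta$ of $W(S)$, the arcs $\alpha$ preceding $\beta$ span a connected complex. Hence $s_\alpha(\beta)$ does not depend on $\alpha$. Every edge of $W(S)$ lies in some $W(S_\alpha)$, so the family is a global section. This proves the claim.

For $n\ge14$, the universal covering is trivial over each $W(S_\sigma)$ with $|\sigma|=4$. We descend as before. ∎

Let $c$ be an admissible curve in $S$, and let $\alpha$ be an arc meeting it once. Let $S'$ be $S$ cut along $\alpha$, and let $S''$ be $S'$ cut along $c$. Assume that $S'$ has genus at least 6 and that $S''$ is connected. Part (a) below is a case of the stabilization lemma of [C-S]. Part (b) follows the method of [Br].

**Proposition 1.** (a) *The group $G(S)$ is generated by $G(S')$ and $T_c$.*

(b) *Let $d\subset S'$ be an admissible curve that meets $c$ once and does not separate $S''$. Let $E$ be a group generated by a subgroup $E'$ and an element $t$. Let $\rho:E\to G(S)$ satisfy $\rho(E')=G(S')$ and $\rho(t)=T_c$. Suppose that $t$ commutes with a subgroup $E''\subset E'$ with $\rho(E'')=G(S'')$, and braids with an element $s\in E'$ with $\rho(s)=T_d$. Then $\ker\rho$ is the normal closure of $E'\cap\ker\rho$.*

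**Proof.** Take $p,q,\omega$ from $\alpha$. Then $n(S)\ge14$. By Lemma 4, the group $G(S)$ is transitive on the vertices, the edges and the triangles of $W(S)$. It preserves the order of the arcs in a simplex. The stabilizer of $\alpha$ is $G(S')$. The pair $\epsilon=(\alpha,T_c\alpha)$ is an edge with stabilizer $G(S'')$. Since $W(S)$ is connected, (a) follows.

For (b), divide by the normal closure of $E'\cap\ker\rho$, so that $\rho$ is injective on $E'$. Consider the graph with vertices $E/E'$ and edges $E/E''$, in which $gE''$ joins $gE'$ to $gtE'$. It is connected, and it is a regular covering of the 1-skeleton of $W(S)$ with group $\ker\rho$.

The triple $(\alpha,T_c\alpha,T_dT_c\alpha)$ is a triangle with sides $\epsilon$, $T_d\epsilon$ and $T_cT_d\epsilon$. Its boundary lifts to a closed path, because $tstE'=stsE'=stE'$. So the covering extends over all triangles. By Lemma 5 it is trivial. ∎

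## §4. The two relations

Write $a=\sigma_1$ and $b=\sigma_2$. Let $Y(q,r)$ be the tree formed by a chain $x_1,\dots,x_{q+r-1}$, a vertex $c$ joined to $x_q$, and a vertex $e$ joined to $c$. Up to diffeomorphism it has only one realization as an oriented neighborhood of curves, since it has only one branch vertex and this vertex is trivalent.

For the word $a^qba^rb^2$, and for its reverse, the group $B(w)$ is $A(Y(q,r))$. Indeed, the $x_i$ are the half twists of a disc with points $1,\dots,q+r$. The chord $c$ is a line $\ell$ that cuts off the first $q$ points, and $e$ crosses no chord of color 1. The relations (2) follow because the product $B_q\times B_r$ of braid groups commutes with $c$ and $e$.

We put
$$\Theta=Y(4,11),\qquad Y_0=Y(3,8).$$
Their surfaces have connected boundary and genus 8 and 6. We place $Y_0$ in $\Theta$ on the vertices $x_2,\dots,x_{11},c,e$. In $A(\Theta)$ let
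$$a_1=x_4,\qquad a_2=(x_3x_4)*x_5,\qquad a_3=(x_2x_3\cdots x_8)*x_9,$$
$$\Delta=x_2\cdot x_3x_2\cdot x_4x_3x_2\cdot x_5x_4x_3x_2\cdot x_6x_5x_4x_3x_2,\qquad x_\circ=(c\Delta)*c .$$
The two relators are
$$R=\big[\,(a_1a_3)*c,\ (a_2e)*c\,\big],$$
$$Z=(x_1x_2x_3x_\circ x_5x_6x_7x_8)^{15}\,(x_1x_2\cdots x_8)^{-18}.$$
Their degrees are $0$ and $-24$.

The relator $R$ is of the kind found by Labruère [La]. Its two curves lie like the two diagonals of a block in the second example of [AC2, §4]. The pair $c,\ \Delta*c$ is, up to conventions, the pair behind Wajnryb's relation [W].

**Lemma 6.** *The elements $R$ and $Z$ act trivially on the surface of $\Theta$. Their normal closure is the normal closure of $RZ$.*

**Proof.** The chords $a_1=x_{4,5}$, $a_2=x_{3,6}$ and $a_3=x_{2,10}$ are nested. So the disjoint curves $a_1,a_2,a_3,e$ cross $c$ in this cyclic order. The image of $c$ under $a_1a_2^{-1}a_3e^{-1}$ runs beside $c$. At each of the four curves it turns away from $c$, follows that curve, and returns on the other side of $c$. It is therefore disjoint from $c$. Applying $a_2e$ to both curves gives $R$.

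For $Z$, let $D$ be a round disc that contains the points $2,\dots,7$, placed symmetrically on its horizontal diameter, with $\ell$ as vertical diameter. Its double cover $\Sigma$ is a neighborhood of $x_2,\dots,x_6$. The arc $\gamma=c\cap\Sigma$ is a lift of $\ell$, and it joins the two boundary components of $\Sigma$.

The element $\Delta$ lifts the half turn of $D$. So $\Delta(\gamma)$ follows half of one boundary component, then the other lift of $\ell$, then half of the other component. It meets $\gamma$ only at the ends, and it leaves both ends in the direction of a right twist. Hence $\lambda=\gamma\cup\Delta(\gamma)$ is a simple closed curve in $\Sigma$ that meets $c$ once, and $\Delta(c)=T_\lambda(c)$. It follows that $\lambda=T_c\Delta(c)$ is the curve of $x_\circ$.

The projection of $\lambda$ covers $\ell$ twice and each half of $\partial D$ once. So $\lambda$ meets $x_1$ and $x_7$ once, and it misses $x_2,x_3,x_5,x_6,x_8$. These eight curves form a tree $E_8$ with center $x_7$ and legs $(x_8)$, $(x_6,x_5)$ and $(\lambda,x_1,x_2,x_3)$.

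The neighborhood of this tree lies in the neighborhood of the chain $x_1,\dots,x_8$. Both have genus 4 and connected boundary, so their boundaries are isotopic. The boundary twist is the 15th power of any Coxeter element of $E_8$, and the 18th power of one of $A_8$ [Ma]. This gives $Z$.

Finally suppose that $RZ=1$. Then $x=x_{10}$ commutes with $R$, since it commutes with $Z$. Write $R=[g,h]=gg_1^{-1}$ with $g_1=h*g$. The element $x$ commutes with $h$ and braids with $g=(a_1*c)^{-1}*a_3$. So it also braids with $g_1$. Therefore
$$x*g=g^{-1}*x=g_1^{-1}*x=x*g_1,$$
and $R=1$. ∎

Let $K_0$ be the kernel of the action of $A(Y_0)$ on its surface.

**Proposition 2.** *The kernel of the action of $E=A(\Theta)/\langle\!\langle R\rangle\!\rangle$ is the image of $K_0$, and it is central in $E$.*

**Proof.** Pass from $Y_0$ to $\Theta$ through $Y(3,9)$, $Y(3,10)$ and $Y(3,11)$, lengthening one leg each time. The surfaces $S''$ of these four steps are those of $Y(3,7)$, $Y(3,8)$, $Y(3,9)$ and $Y(2,11)$. They satisfy (B). So Proposition 1 shows that the kernel is the normal closure of $K_0$. It remains to prove that $K_0$ is central.

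Let $Y'=Y(3,9)$ be spanned by $x_2,\dots,x_{12},c,e$. Adjoin the chord $e'=x_{1,14}$. We get a tree $Y''$ in which $e$ and $e'$ are both leaves at $c$. Put $y=x_3$, $v=x_4$, $z=x_5$ and $u=e'e^{-1}$.

*Two commutations.* The arcs $v*y$, $v*z$ and $e'$ are disjoint and cross $\ell$ once each, in this order. The group $B_4\times B_{11}$ is transitive on such triples, so the relation $R$ holds for this triple. Conjugating it by $v^{-1}$ and putting $\hat c=v^{-1}*c$, we get
$$[\,z*\hat c,\ (uy)*\hat c\,]=1.\tag{4}$$

Let $H$ be $A(Y'')$ modulo (4). It maps to $E$, and it acts on the neighborhood $N''$ of $Y''$. Put $\xi=\hat c*u$. The element $\hat c$ braids with $y$ and $z$, and $u$ commutes with them. Conjugating (4) by $\hat c$, and by $\hat cu^{-1}$, gives $[z,\xi*y]=1$ and $[\xi^{-1}*z,y]=1$. Thus in $H$
$$z\ \text{commutes with}\ \eta=[\xi,y],\qquad y\ \text{commutes with}\ \zeta=[\xi^{-1},z].\tag{5}$$

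*Point pushing.* The curves $e$ and $e'$ bound a pair of pants with a boundary component $\delta$ of $N''$. Filling $\delta$ gives a copy of the neighborhood $N'$ of $Y'$. The mapping classes killed by this filling form an extension of the point pushing group $\pi_1(N')$ by $\langle T_\delta\rangle$. Since $\delta$ has winding number $\pm1$, no nontrivial power of $T_\delta$ preserves the framing. So the framed classes killed by the filling embed equivariantly in $\pi_1(N')$. The element $u$ gives a loop parallel to $e$.

Consider the three subtrees of type $D$ spanned by $e,e',c,v$ alone, together with the left leg $x_3,x_2$, and together with the right leg $x_5,\dots,x_{12}$. Let $U_0,U_y,U_z$ be the kernels of the folding $e'\mapsto e$ on their Artin groups. By (D), these kernels embed in $H$. They also embed in the fundamental groups of the neighborhoods of the folded chains.

Suppose that a loop $\gamma$ lies in the neighborhood of a chain and crosses the next curve $x$ once. Then $T_x(\gamma)$ and $\gamma\,T_x(\gamma)^{-1}$ each pass once through the new handle, and each crosses the curve after $x$ once. Either loop, together with the old fundamental group, generates the new one.

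Starting from $u$, this shows that $U_0,U_y,U_z$ are the full fundamental groups. The loop $\xi$ crosses $y$ and $z$ once each. So it also shows that
$$U_y=\langle U_0,\ \eta,\ x_2*\eta\rangle,\qquad U_z=\langle U_0,\ \zeta,\ x_6*\zeta,\ \dots,\ (x_{12}\cdots x_6)*\zeta\rangle .$$

The subgroup $U=\langle U_y,U_z\rangle$ of $H$ thus has $3+2+8=13$ generators. It maps onto $\pi_1(N')$, which is free of rank 13. Free groups of finite rank are Hopfian, so $U$ acts faithfully on $N''$.

Moreover, $A(Y')$ normalizes $U$. The elements $e,c,v$ normalize both $U_y$ and $U_z$. The left leg normalizes $U_y$, and by (5) it commutes with the listed generators of $U_z$ outside $U_0$. The right leg is treated in the same way.

*Centrality.* Let $K'$ be the kernel of the action of $A(Y')$. It normalizes $U$ and acts trivially on $N''$. Since $U$ acts faithfully, $K'$ commutes with $u$.

We return to $E$. The element $x_{14}$ commutes with $A(Y')$ and braids with $e'$. So $K'$ commutes with $(x_{14}u)*x_{14}=e'$, and hence with $e$. All vertices of $Y'$ are conjugate to $e$ in $A(Y')$, and $A(Y')$ normalizes $K'$. So $K'$ commutes with all of them.

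Finally, $K_0\subset K'$ also commutes with $x_{13}$. The vertices of $Y'$ together with $x_{13},x_{14},e'$ generate $E$. ∎

## §5. Reduction of words

Call a word $w$ *rich* if $\rho_w$ is onto and $B(w)$ receives a copy of $Y_0$. By a copy we mean a homomorphism $A(Y_0)\to B(w)$ that sends the vertices to conjugates of chords, whose curves intersect in the pattern $Y_0$. Richness is invariant under equivalence.

**Lemma 7.** (a) *A rich word stays rich when we insert a letter such that the curve of some new chord meets the curve of an old chord exactly once. This condition holds if the color of the new letter already occurs twice.*

(b) *Let $w$ contain the cyclic subword $a^3ba^8b^2$. Suppose that for each $i\ge3$ some chord of color $i$ crosses a chord of color $i-1$, except that the last color may instead occur only once. Then $w$ is rich.*

**Proof.** Part (a) is Proposition 1(a), with $\alpha$ the cocore of the new band. For (b), the subword is rich by (B). Insert the remaining letters color by color. Begin each new color with the two ends of a crossing chord. ∎

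A *reduction* passes from a word equivalent to $w'\sigma_i^2$ to the word $w'\sigma_i$. We require that $w'$ be rich, and that the insertion from $w'$ to $w'\sigma_i$ satisfy the condition of Lemma 7(a). We say that $w$ *reduces to $\Theta$* if reductions and equivalences lead from $w$ to $a^4ba^{11}b^2$ or to its reverse. The substitutions of Lemma 1 then give an explicit homomorphism
$$\iota:A(\Theta)\to B(w).$$

**Proposition 3.** *Suppose that $w$ reduces to $\Theta$ and that $S(w)$ has genus at least 10. Then $B(w)/\langle\!\langle\iota R\rangle\!\rangle$ is a central extension of $G(w)$ by an infinite cyclic group generated by $\iota Z$. Hence*
$$G(w)=B(w)/\langle\!\langle\iota R,\iota Z\rangle\!\rangle=B(w)/\langle\!\langle\iota(RZ)\rangle\!\rangle.$$

**Proof.** For each word in the sequence, write $E(w)=B(w)/\langle\!\langle\iota R\rangle\!\rangle$. We prove by induction that $E(w)\to G(w)$ is onto, and that its kernel is central and equal to the image of $K_0$. For $\Theta$ this is (B) and Proposition 2.

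Assume the statement for $w'\sigma_i$, with kernel $C$, and let $w=w'\sigma_i^2$. Let $t$ be the chord joining the last two letters, and let $\alpha$ be the cocore of the last band. Then $S'=S(w'\sigma_i)$ and $S''=S(w')$. The chord $t$ commutes with $B(w')$. It braids with the chord $d$ given by the condition of Lemma 7(a), and $d$ does not separate $S''$. By Proposition 1, the map $E(w)\to G(w)$ is onto and its kernel is the normal closure of $C$. So it suffices to show that $C$ lies in the image of $B(w')$, since it then commutes with $t$.

We have two copies $j_0,j_1:A(Y_0)\to E(w'\sigma_i)$. The first comes from $\iota$, and the second from the richness of $w'$. The surface $S'$ has genus at least 8. By Lemma 4, an element of $G(S')$ carries one system of curves to the other.

After a conjugation we thus have $j_1(x)=j_0(x)\theta_x$ with $\theta_x\in C$, for each vertex $x$. The braid relations force all $\theta_x$ to equal one element $\theta$, and $\theta$ has degree 0. So $j_1(k)=j_0(k)\theta^{\deg k}$ for $k\in K_0$. Write $\theta=j_0(k_0)$ with $k_0\in K_0$. Then $\theta=j_1(k_0)$, and it follows that $j_1(K_0)=C$. The conjugation fixes $C$, so the induction is complete.

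All chords are conjugate in $B(w)$, so the degree identifies $H_1(E(w))$ with $\mathbb Z$. For the final word, with central kernel $C$, we have the exact sequence
$$H_2(G(w))\to C\to\mathbb Z\to H_1(G(w))\to0.$$
By (C), the degree maps $C$ isomorphically onto $24\mathbb Z$. By Lemma 6 the element $\iota Z$ lies in $C$, and its degree is $-24$. ∎

**Proposition 4.** *Let $m\ge3$, and let the braid of $w$ be $\Omega u$ with $u$ positive. If $H_1(S(w))$ has rank $\mu\ge50$, then $w$ reduces to $\Theta$.*

**Proof.** Let $\sigma_j$ be a most frequent letter of $u$, occurring $k$ times. Put $J_l=\sigma_l\cdots\sigma_2\,a^2\,\sigma_2\cdots\sigma_l$ for $l\ge2$. These braids commute with one another and with $a$. We have
$$\Omega a^k=a^{k+2}J_2\cdots J_{m-1}\quad(m\ge4),\qquad \Omega a^k=a^{k+4}J_2J_2\quad(m=3).\tag{6}$$

Let $N$ be the number of letters $a$ in (6). For $m\ge4$ the word $u$ has length $\mu-(m-1)^2$, so
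$$N=k+2(m-1)\ \ge\ \frac{\mu}{m-1}+(m-1)\ \ge\ 2\sqrt\mu\ >\ 14.$$
For $m=3$ it has length $\mu-10$, so $k\ge20$. In both cases $N\ge15$.

*A supply of rich words.* In colors 1 and 2, each factor $J_l$ reads $baab$. If (6) has two such factors, arrange it as $a^hJa^3J'$. Otherwise arrange it as $a^hJaJ'J''\cdots$. The factors may be put in any order, and $h\ge1$.

Take the two letters $b$ of the first factor, the next three letters $a$, and the next letter $b$. There follow, cyclically, $N-5\ge10$ letters $a$. The crossings required in Lemma 7(b) are supplied by $J_{m-1}$ and $J_{i-1}$. So that lemma shows that the word is rich after any one of these deletions:

- one letter of $a^h$;
- the last letter of the last factor;
- the two letters $a$ of the last factor.

In particular $a^k\Omega\sigma_i^{-1}$ is rich for every $i$. So is $\sigma_j^k\Omega\sigma_i^{-1}$. Indeed, this braid is divisible by $\Delta_m$. Hence conjugations by $\Delta_m$ and by $\delta_m=\sigma_1\cdots\sigma_{m-1}$ are equivalences. With the first we arrange $i\ge j$, and with the second we shift $j$ to 1.

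*Removing letters of $u$.* Let $u=u_1\sigma_iu_2$ with $i\ne j$. The central braid $\Omega$ is a power of $\delta_m$. So $\Omega\sigma_i^{-1}$ has a word $V$ in which every color occurs at least twice. Then $\Omega u\sim(u_2u_1V)\sigma_i^2$. The word $u_2u_1V$ contains $\sigma_j^kV$, so it is rich by Lemma 7(a). This reduction gives $\Omega u_1u_2$. Repeating it, we reach $\Omega\sigma_j^k\sim\Omega a^k$.

*Removing a strand.* Let $m\ge4$. Put $J_{m-1}$ last and reduce its square $a^2$. We have
$$\sigma_{m-1}\cdots\sigma_2\sigma_1\sigma_2\cdots\sigma_{m-1}=\sigma_1\cdots\sigma_{m-2}\sigma_{m-1}\sigma_{m-2}\cdots\sigma_1 .$$
So the last color can be removed, which leaves $\Delta_{m-1}^2a^k\sigma_1\cdots\sigma_{m-2}\sigma_{m-2}\cdots\sigma_1$. If $m\ge5$, this has the same form as $w$, with $k+2$ letters $a$ after the full twist. The number $N$ is unchanged, and we repeat both steps with $j=1$. If $m=4$, we have reached $\Delta_3^2b^2a^n$ with $n=N-4\ge11$.

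If $m=3$ from the start, write $\Omega a^k=\Delta_3^2\,ba^2b\,a^n$ with $n=k+2$. Reduce the displayed square. Here $w'=\Delta_3^2b^2a^n\sim J_2a^3b^2a^{n-1}$ is rich. The result equals $bJ_2a^3ba^n$. Now reduce a square in $a^3$. Here $w'=bJ_2aba^n=b^2a^3ba^{n+1}$ is rich. The result is again $\Delta_3^2b^2a^n$.

*The last step.* We have $\Delta_3^2b^2a^n\sim ba^2b\,a^3b^2a^{n-1}$. Reduce the first square, with $w'=b^2a^3b^2a^{n-1}$. Using $bab=aba$, the result is equivalent to $ba^4b^2a^n$. Finally shorten $a^n$ to $a^{11}$. All words $w'$ that occur are rich by Lemma 7(b). ∎

## §6. Generators and relations for the geometric monodromy group

**Theorem 1.** *Let $f$ be an isolated plane curve singularity with $\mu\ge50$, not of type $A$ or $D$, and let $P$ be a Chebyshev divide of $f$. Let $\iota:A(\Theta)\to B(P)$ be the homomorphism given by Lemma 3 and Proposition 4. Then*
$$\Gamma_f\cong B(P)/\langle\!\langle\iota R,\iota Z\rangle\!\rangle=B(P)/\langle\!\langle\iota(RZ)\rangle\!\rangle,$$
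*and the $\mu$ vertices of the diagram correspond to right Dehn twists about vanishing cycles. The quotient by $\iota R$ alone is a central extension of $\Gamma_f$ by $\mathbb Z$.*

Let $B_{p,q}$ be generated by elements $t_{i,j}$ with $1\le i<p$ and $1\le j<q$, subject to the following relations.

- The pairs $\{t_{i,j},t_{i,j+1}\}$, $\{t_{i,j},t_{i+1,j}\}$ and $\{t_{i,j+1},t_{i+1,j}\}$ braid. All other pairs commute.
- The element $t_{i,j}*t_{i,j+1}$ commutes with $t_{i+1,j}$ and with $t_{i-1,j+1}$, whenever these exist.

Lönne's theorem says that $B_{p,q}\cong\pi_f$ for $f=y^p-x^q$. The generators correspond to the loops of a distinguished system of vanishing cycles [Lö; B-L, Corollary 1].

**Theorem 2.** *Let $f=y^p-x^q$ with $3\le p\le q$ and $q\ge16$. Then $\Gamma_f$ is $B_{p,q}$ modulo the single relation $RZ=1$, in which*
$$x_i=t_{1,i+2}\ \ (1\le i\le9),\qquad e=t_{2,1},\qquad c=(t_{2,2}t_{2,3}t_{2,4})*t_{2,5}.$$
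*The kernel of the geometric monodromy representation $\pi_f\to\Gamma_f$ is the normal closure of this element.*

**Theorem 3.** *Let $f$ be irreducible with $\mu\ge20$, not of type $A$, and let $d_f$ be the determinant of its knot. Put $Y=Y(4,\mu-5)$ if $d_f\equiv\pm3(\mu-1)\pmod 8$, and $Y=Y(6,\mu-7)$ otherwise. Then, with $\Theta$ placed as a subtree of $Y$,*
$$\Gamma_f\cong A(Y)/\langle\!\langle RZ\rangle\!\rangle .$$

**Proof of Th. 1.** The singularity is not simple, so the braid of $w_P$ is $\Omega u$ with $u$ positive. The fiber has at most $m$ boundary components, and $(m-1)^2\le\mu$. So its genus is at least $(\mu-\sqrt\mu)/2>10$. Now apply Lemmas 2 and 3 and Propositions 3 and 4. ∎

**Proof of Th. 2.** Take $w=\delta_p^q$. Let $t_{i,j}$ be the brick between the $j$-th and the $(j+1)$-st letter of color $i$. Then $B(w)=B_{p,q}$, by the proof of Lemma 3 with the $t_{i,j}$ as path chords. The middle step of that proof is simpler here: of two noncrossing chords, one is a word in path chords that do not cross the other, and the other is a word in chords that cross none of these.

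We reduce $w$ to $\Theta$ by deleting letters. The braid relations used will never involve the deleted letter, so $\iota$ is induced by the inclusion of a subword.

Let $m\ge4$ and $2\le n\le q$. The identity $\delta_m\delta_{m-1}=\sigma_2\cdots\sigma_{m-1}\delta_m$ gives
$$\delta_{m-1}^{q-n}\delta_m^n=\big(\delta_{m-1}^{q-n}\delta_m^{n-2}\sigma_2\cdots\sigma_{m-1}\delta_{m-1}\big)\sigma_{m-1}^2 .$$
The word $w'$ in parentheses is rich by Lemma 7(b). The last brick of color $m-1$ in $w'\sigma_{m-1}$ encloses exactly one letter of color $m-2$, so it crosses a chord of $w'$. Thus deleting the last letter is a reduction, and up to rotation it lowers $n$ by one. At $n=1$ we remove the last color. In this way we reach $(ab)^q$.

Number the letters of $(ab)^q$ as $a^{(1)}b^{(1)}\cdots a^{(q)}b^{(q)}$. Delete, in this order,
$$b^{(5)},\ b^{(4)},\ b^{(3)},\ a^{(2)},\ b^{(q)},\ b^{(q-1)},\ \dots,\ b^{(7)}.$$
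What remains is the cyclic word $a^4ba^{q-5}b^2$. Each deleted letter ends a cyclic block $\sigma_i\sigma_j\sigma_i\sigma_j=\sigma_j\sigma_i\sigma_j^2$. The corresponding word $w'$ contains the final word with at most one letter $a$ missing, so it is rich. We then shorten $a^{q-5}$ to $a^{11}$ from its far end. The chords $x_i,e,c$ are those in the statement. Proposition 3 and Lemma 2 give the presentation.

Now let $\rho:B_{p,q}\cong\pi_f\to\Gamma_f$ be the monodromy representation. It sends the vertices of $\Theta$ to right twists about homologically independent curves. These twists satisfy the Artin relations, so the curves intersect in the pattern $\Theta$. By Lemma 6, $\rho$ kills $RZ$. It therefore induces a surjection from $B_{p,q}/\langle\!\langle RZ\rangle\!\rangle\cong\Gamma_f$ onto $\Gamma_f$. The group $\Gamma_f$ is finitely generated and, as a subgroup of a mapping class group, residually finite. So it is Hopfian, and this surjection is an isomorphism. ∎

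**Proof of Th. 3.** The surfaces of both trees have connected boundary and genus $\mu/2\ge10$. Both words reduce to $\Theta$ by shortening the powers of $a$. So Proposition 3 presents their framed mapping class groups.

By (A) and (C), it remains to match the Arf invariants. That genus and Arf invariant determine $\Gamma_f$ was observed in [F]. On each of our surfaces, the quadratic form of the framing and the Seifert form modulo 2 both take the value 1 on a basis of bricks. So the Arf invariant of the framing is that of the knot. It vanishes exactly when the determinant is $\pm1$ modulo 8 [Le].

The determinant for $Y(q,r)$ is $3(q+r)-2qr$, up to sign. For our two trees it is congruent to $3(\mu-1)$ and to $3(\mu-1)+4$ modulo 8. So their Arf invariants differ, and the stated rule selects the tree that matches $f$. ∎

**Problem.** Together with (D), these theorems leave out only finitely many topological types, all with $\mu<50$. Among them are $E_6$, $E_7$ and $E_8$. There the genus is too small for Lemma 5 and for (C), and our method gives no presentation. We also do not know whether the kernel of $\pi_f\to\Gamma_f$ is the normal closure of one element for every $f$ in Theorem 1. This would follow if $B(P)\to\Gamma_f$ lifts to a surjection $B(P)\to\pi_f$.
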